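\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\usepackage{mathptmx}
\usepackage{ntheorem}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\I}{I}
\DeclareMathOperator{\dist}{dist}

\newcommand{\DD}{{\cal D}}
\newcommand{\EE}{{\cal E}}
\newcommand{\FF}{{\cal F}}
\newcommand{\PP}{{\cal P}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Natural}{\mathbb{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand\qed{\hfill\hbox{\rlap{$\sqcap$}$\sqcup$}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Free energy in the vector perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the spherical perceptron with $\kappa$ orthonormal weight vectors, in which every Gaussian pattern contributes an arbitrary bounded continuous function of its $\kappa$ projections. We show that the free energy and the ground state energy are given in the limit by Parisi formulas over monotone paths of positive-semidefinite matrices. The ground state formula was conjectured by Montanari and Zhou in the setting of projection pursuit. As consequences, we find the set of distributions obtainable by projecting a Gaussian cloud onto $\kappa$ directions, which turns out to be convex, the training error of multi-index models with non-convex loss, and the optimal margin of a two-layer network of fixed width. Both bounds on the free energy rest on Panchenko's synchronization of overlap blocks. For the lower bound, we combine it with an interpolation that exchanges the patterns for quadratic ones.
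\end{abstract}

\section{Introduction and main results}

In the spherical perceptron of Gardner \cite{Gardner}, a configuration is a point on the sphere of radius $\sqrt{N}$ in $\Reals^N$, and its energy is a sum of functions of its scalar products with $M$ random patterns. In this paper a configuration will consist of $\kappa\geq 1$ orthogonal points of this sphere, written as the columns of a matrix in
\begin{equation}
\Sigma_N=\bigl\{\sigma\in\Reals^{N\times\kappa} \mid \sigma^T\sigma=NI\bigr\}.
\end{equation}
The patterns $(g_a)_{a\leq M}$ are independent standard Gaussian vectors in $\Reals^N$, and $M/N\to\alpha\in(0,\infty)$. They carry i.i.d. marks $y_a\in\Reals^m$, independent of the patterns, whose law does not depend on $N$. Given a potential $u$ in the space $C_b$ of bounded continuous functions on $\Reals^\kappa\times\Reals^m$, the Hamiltonian is
\begin{equation}
H_N^u(\sigma)=\sum_{a\leq M}u\bigl(\xi_a(\sigma),y_a\bigr),
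\,\mbox{ where }\,
\xi_a(\sigma)=\frac{\sigma^Tg_a}{\sqrt{N}}\in\Reals^\kappa.
\label{Ham}
\end{equation}
If $d\sigma$ denotes the uniform probability measure on $\Sigma_N$, the free energy is
\begin{equation}
F_N(u)=\frac{1}{N}\,\e\log\int_{\Sigma_N}\exp H_N^u(\sigma)\,d\sigma.
\label{FE}
\end{equation}

This model has two common interpretations. In \emph{projection pursuit}, one looks for a $\kappa$-dimensional projection of a data cloud that appears non-Gaussian, and wants to know what can be found in pure noise. Diaconis and Freedman \cite{DF} showed that nothing can be found when $M/N\to\infty$. When $M$ is proportional to $N$, exceptional projections exist, and inner and outer bounds for them were obtained in \cite{BKN, MZ1}. Montanari and Zhou \cite{MZ2} used the replica method to conjecture a formula for $\max_\sigma H_N^u(\sigma)$ for every $\kappa$, and studied the values reached by a class of iterative algorithms. In \emph{learning theory}, the columns of $\sigma$ are the weights of $\kappa$ hidden units, and $-H_N^u$ is the empirical risk. Such networks have been studied in physics since the early nineties (see e.g. \cite{BHS, MoZe}), and replica symmetry breaking is expected already for $\kappa=1$ when $u$ is not concave \cite{GR, FP}.

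For a long time, exact results required replica symmetry. They cover convex problems \cite{ST, Stojnic, TOH}, non-convex problems under additional conditions \cite{Vil, AMS}, and the Bayes-optimal setting \cite{Aubin}. Recently, the free energy of the Ising perceptron with one weight vector and a general bounded potential was computed in \cite{OAI}. We understand that a companion preprint treats one spherical weight vector, and we claim nothing new in Theorem \ref{ThFE} below when $\kappa=1$. There has also been decisive progress on non-convex vector spin glasses \cite{CHI, Chen}, but these results concern Gaussian Hamiltonians, which (\ref{Ham}) is not. To our knowledge, for $\kappa\geq2$ and general $u$, even the existence of the limit of (\ref{FE}) was open.

The difficulty for $\kappa\geq 2$ is that the overlap of two replicas,
\begin{equation}
R_{\ell,\ell'}=\frac{1}{N}(\sigma^\ell)^T\sigma^{\ell'},
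\label{Rll}
\end{equation}
is a $\kappa\times\kappa$ matrix with no reason to be symmetric, while the effect of one more pattern on the free energy depends on the whole array of these matrices. The tool that removes this difficulty is the synchronization mechanism discovered by Panchenko for the Potts spin glass \cite{PPSG}. After a small perturbation, the overlap becomes symmetric and moves along a single monotone path. Adding a pattern then changes the free energy by an explicit functional of this path. We will exploit two features of this functional. It is monotone in the path, which leads to the upper bound. For a quadratic potential it equals, up to sign, the entropy term in the formula below, which leads to the lower bound.

Let us define the functionals. Let $\Gamma_\kappa$ be the cone of symmetric positive-semidefinite $\kappa\times\kappa$ matrices, with its usual order. For $r\geq0$, consider numbers
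\begin{equation}
x_{-1}=0<x_0<\ldots<x_r
\label{xs}
\end{equation}
and matrices in $\Gamma_\kappa$,
\begin{equation}
\gamma_{-1}=0\leq\gamma_0\leq\ldots\leq\gamma_r\leq\gamma_{r+1}=I.
\label{gammas}
\end{equation}
Let $z_0,\ldots,z_{r+1}$ be independent centered Gaussian vectors with covariances $\gamma_j-\gamma_{j-1}$, and let $y$ be an independent mark. Starting from $X_{r+1}=u(z_0+\ldots+z_{r+1},y)$, we set
\begin{equation}
X_j=\frac{1}{x_j}\log\e_{j}\exp x_jX_{j+1}\ \mbox{ for } 0\leq j\leq r,
\qquad
V_u(x,\gamma)=\e X_0,
\label{Xj}
\end{equation}
where $\e_j$ integrates $z_{j+1}$ only. For a positive-definite matrix $C$, let
\begin{equation}
\Lambda_j=C+\sum_{j\leq i\leq r}x_i(\gamma_{i+1}-\gamma_i)\ \mbox{ for } 0\leq j\leq r+1,
\label{Lambda}
\end{equation}
and
\begin{equation}
S_C(x,\gamma)=\frac12\tr(\Lambda_0^{-1}\gamma_0)+\sum_{0\leq j\leq r}\frac{1}{2x_j}\log\frac{\det\Lambda_j}{\det\Lambda_{j+1}}.
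\label{SC}
\end{equation}
When $x_r=1$, we identify $(x,\gamma)$ with the path $\pi$ equal to $\gamma_j$ on $(x_{j-1},x_j]$, and write $V_u(\pi)$ and $S_C(\pi)$. We denote by $\Pi$ the set of these discrete paths, and by $\Pi_0$ the subset on which $I-\gamma_r$ is positive-definite. For $\pi\in\Pi_0$, we take $C=0$ in (\ref{Lambda}) and define the Crisanti--Sommers entropy
\begin{equation}
S(\pi)=\frac12\tr(\Lambda_0^{-1}\gamma_0)+\sum_{0\leq j\leq r-1}\frac{1}{2x_j}\log\frac{\det\Lambda_j}{\det\Lambda_{j+1}}+\frac12\log\det\Lambda_r.
\label{Spi}
\end{equation}

\begin{theorem}\label{ThFE}
For all $\kappa\geq1$, $\alpha>0$ and $u\in C_b$,
\begin{equation}
\lim_{N\to\infty}F_N(u)=\PP(u):=\inf_{\pi\in\Pi_0}\bigl(\alpha V_u(\pi)+S(\pi)\bigr).
\label{Parisi}
\end{equation}
\end{theorem}
At zero temperature the restriction $x_r=1$ disappears, and the potential is replaced by
\begin{equation}
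u^C(z,y)=\sup_{v\in\Reals^\kappa}\Bigl(u(z+v,y)-\frac12(C^{-1}v,v)\Bigr).
\end{equation}

\begin{theorem}\label{ThGS}
For all $\kappa\geq1$, $\alpha>0$ and $u\in C_b$, almost surely,
\begin{equation}
\lim_{N\to\infty}\frac1N\max_{\sigma\in\Sigma_N}H_N^u(\sigma)=\EE(u):=\inf_{r,x,\gamma,C}\bigl(\alpha V_{u^C}(x,\gamma)+S_C(x,\gamma)\bigr).
\label{GS}
\end{equation}
\end{theorem}
Next, consider the empirical distributions of all projections,
\begin{equation}
\FF_N=\bigl\{\nu_\sigma \mid \sigma\in\Sigma_N\bigr\},
\,\mbox{ where }\,
\nu_\sigma=\frac1M\sum_{a\leq M}\delta_{(\xi_a(\sigma),y_a)}.
\end{equation}
We equip probability measures on $\Reals^\kappa\times\Reals^m$ with the bounded Lipschitz metric. By itself, (\ref{GS}) describes only the convex hull of $\FF_N$, but it turns out that no information is lost.

\begin{theorem}\label{ThPP}
Almost surely, $\FF_N$ converges in the Hausdorff distance to the compact convex set of probability measures
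\begin{equation}
\FF=\Bigl\{\nu \;\Big|\; \alpha\int u\,d\nu\leq\EE(u)\mbox{ for all }u\in C_b\Bigr\}.
\end{equation}
\end{theorem}

The marks allow us to include supervised learning. Let $\Theta_*\in\Reals^{N\times d}$ have orthonormal columns, with $d$ fixed, and let each pattern receive a label $t_a\in\Reals$ by passing $s_a=\Theta_*^Tg_a$ through a fixed channel. To weights $\Theta\in\Reals^{N\times\kappa}$ we associate $A=\Theta_*^T\Theta$ and $B=(\Theta^T\Theta-A^TA)^{1/2}$. Let $\DD\subset\Reals^{d\times\kappa}\times\Gamma_\kappa$ be non-empty and compact.

\begin{corollary}\label{CorERM}
For any bounded continuous loss $\ell$, almost surely,
$$
\lim_{N\to\infty}\,\min_{\Theta\,:\,(A,B)\in\DD}\frac1M\sum_{a\leq M}\ell(\Theta^Tg_a,t_a)=-\frac1\alpha\max_{(A,B)\in\DD}\EE(u_{A,B}),
$$
where the mark is $y=(s,t)$ and $u_{A,B}(z,y)=-\ell(A^Ts+Bz,t)$.
\end{corollary}

Our last result concerns constraints that must hold for every pattern. Let $f\colon\Reals^\kappa\to\Reals$ be Lipschitz and positively homogeneous of degree one, for example, the two-layer network $f(z)=\sum_kc_k\max(z_k,0)$. Let $\|\cdot\|_{HS}$ be the Hilbert--Schmidt norm.

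\begin{theorem}\label{ThMargin}
If the marks are uniform on $\{-1,+1\}$, then the optimal margin
$$
\max_{\|\Theta\|_{HS}=1}\,\min_{a\leq M}\,y_af(\Theta^Tg_a)
$$
converges in probability to the supremum of all $b\in\Reals$ such that $\nu\bigl(yf(Bz)\geq b\bigr)=1$ for some $\nu\in\FF$ and some $B\in\Gamma_\kappa$ with $\|B\|_{HS}=1$.
\end{theorem}

\noindent
\emph{Remark 1.} For $\kappa=1$ and $r=0$, the functional in (\ref{Parisi}) is Gardner's replica symmetric expression. To compare (\ref{GS}) with the conjecture in \cite{MZ2}, let $\gamma(t)$, $t\in[0,1]$, pass linearly through the matrices (\ref{gammas}), and let $\mu(t)=x_{j}$ between $\gamma_j$ and $\gamma_{j+1}$. In the absence of marks, $V_{u^C}(x,\gamma)=\phi(0,0)$, where
$$
\partial_t\phi+\frac12\tr(\dot\gamma\,\nabla^2\phi)+\frac{\mu}{2}(\dot\gamma\,\nabla\phi,\nabla\phi)=0,\qquad\phi(1,\cdot)=u^C,
$$
and
$$
S_C(x,\gamma)=\frac12\int_0^1\tr\Bigl(\dot\gamma(t)\Bigl(C+\int_t^1\mu(s)\dot\gamma(s)\,ds\Bigr)^{-1}\Bigr)dt.
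$$
Thus, (\ref{GS}) is the conjectured formula, multiplied by $\alpha$ and written, as usual for Parisi formulas, in terms of step functions.

\medskip
\noindent
\emph{Remark 2.} Let us indicate what is borrowed. Synchronization is quoted from \cite{PPSG, PVS}. The idea of proving the Ghirlanda--Guerra identities at an extremum of a free energy enriched by cascade fields is due to Mourrat \cite{M1, M2}, and to our knowledge it is also the route to the upper bound in the scalar case. Lemma \ref{LemField} is a form of the known duality between the Parisi and Crisanti--Sommers functionals \cite{T-sphere, Ko}. In Section \ref{Sec7}, the differentiability argument is modelled on \cite{PDiff}, and the rounding step is a version of Kashin's theorem \cite{Kashin}. We believe that the interpolation in Section \ref{Sec5} is new. It keeps the dimension fixed, so no cavity computation in $N$ is needed.

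\medskip
\noindent
\emph{Remark 3.} Rotation invariance is used in an essential way, and we do not treat binary weights. We also do not address the uniqueness of minimizers, or whether the patterns can be separated with a margin that tends to zero.

\medskip
In Section \ref{Sec2} we study the functional $V_u$, and in Section \ref{Sec3} we put synchronization in the form that we need. The upper and lower bounds in Theorem \ref{ThFE} are proved in Sections \ref{Sec4} and \ref{Sec5}. Theorem \ref{ThGS} is derived in Section \ref{Sec6}, and the remaining results in Section \ref{Sec7}. Throughout, $L$ denotes constants that do not depend on $N$, and $G$ is the $M\times N$ matrix with rows $g_a$. Its operator norm satisfies $\e\|G\|^2\leq LN$ and, almost surely, $\|G\|^2\leq LN$ for large $N$.

\section{Continuity and monotonicity}\label{Sec2}

Given $\pi\in\Pi$, let $(v_\omega)_{\omega\in\Natural^r}$ be the weights of the Ruelle probability cascades with parameters $x_0<\ldots<x_{r-1}$, and let $\omega^1\wedge\omega^2$ be the length of the common initial segment of two leaves. For $r=0$ there is a single leaf. Attach independent random variables to the non-root vertices of the tree, identically distributed at each depth. Let $Y_r(\omega)$ be a fixed function of the variables on the path to $\omega$, and suppose that the recursion $Y_j=x_j^{-1}\log\e_j\exp x_jY_{j+1}$ gives a finite value $Y_0$. We will use three standard facts (see Theorem 2.9, its proof, and Theorem 4.4 in \cite{SKmodel}).
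\begin{enumerate}
\item[(a)] $\e\log\sum_\omega v_\omega\exp Y_r(\omega)=Y_0$.
\item[(b)] $\e|\log\sum_\omega v_\omega\exp Y_r(\omega)-Y_0|$ is bounded by a constant that depends only on $(x_j)$. Indeed, the difference has the form $\log T'-\log T$, where both $T$ and $T'$ are distributed as the total mass of the unnormalized cascade.
\item[(c)] If two leaves are sampled with weights proportional to $v_\omega\exp Y_r(\omega)$, the event $\omega^1\wedge\omega^2\geq j$ has average probability $1-x_{j-1}$.
\end{enumerate}
Let $z(\omega)$ be a centered Gaussian process in $\Reals^\kappa$ with $\e z(\omega^1)z(\omega^2)^T=\gamma_{\omega^1\wedge\omega^2}$. Let $\la\,\cdot\,\ra_\pi$ denote the average over $z=z(\omega)+z_{r+1}$, where $\omega$ is sampled from $(v_\omega)$ and $z_{r+1}$ is as in (\ref{Xj}). By (a),
\begin{equation}
V_u(\pi)=\e\log\bigl\la\exp u(z,y)\bigr\ra_\pi.
\label{Vrep}
\end{equation}
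Under $\e\la\,\cdot\,\ra_\pi$, the vector $z$ is standard Gaussian and independent of $y$.

We will say that $u_n\to u$ \emph{boundedly} if these functions are uniformly bounded and converge uniformly on compact sets. We call $u\in C_b$ \emph{smooth} if it has bounded continuous derivatives of first and second order in $z$. Every $u\in C_b$ is a bounded limit of smooth functions.

\begin{lemma}\label{LemCont}
If $u_n\to u$ boundedly, then
$$
\lim_{n\to\infty}\limsup_{N\to\infty}\frac1N\e\sup_\sigma\bigl|H_N^{u_n}(\sigma)-H_N^u(\sigma)\bigr|=0
\,\mbox{ and }\,
\lim_{n\to\infty}\sup_{\pi\in\Pi}\bigl|V_{u_n}(\pi)-V_u(\pi)\bigr|=0.
$$
\end{lemma}
\textbf{Proof.} For every $\sigma$,
\begin{equation}
\sum_{a\leq M}|\xi_a(\sigma)|^2\leq\kappa\|G\|^2,
\label{second}
\end{equation}
so at most $\kappa\|G\|^2/T^2$ of the projections have norm larger than $T$. The expected proportion of marks of norm larger than $T$ also vanishes as $T\to\infty$, and on the remaining compact set the convergence is uniform. This proves the first claim. If all the potentials are bounded by $K$, then (\ref{Vrep}) gives $|V_{u_n}(\pi)-V_u(\pi)|\leq e^{2K}\e|u_n-u|(z,y)$ with a standard Gaussian $z$, which proves the second.
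\qed

\medskip
The next lemma says that $V_u$ decreases when the tail integrals of the path increase.

\begin{lemma}\label{LemMon}
Let $u$ be smooth and $K=\sup|\nabla_zu|^2$. If $\pi,\pi'\in\Pi$, $\delta\geq0$ and
\begin{equation}
\int_x^1\bigl(\pi'(s)-\pi(s)\bigr)\,ds\geq-\delta I\ \mbox{ for all }x\in[0,1],
\label{order}
\end{equation}
then $V_u(\pi')\leq V_u(\pi)+K\delta/2$.
\end{lemma}
\textbf{Proof.} Repeating a matrix in (\ref{gammas}) does not change $V_u$, so we can assume that the two paths have the same sequence $(x_j)$. We differentiate along $\pi_t=(1-t)\pi+t\pi'$. View $X_j$ as a function of $z_0+\ldots+z_j$ and $y$, and let $\e'$ be the expectation after the change of density $\prod_{j\leq r}\exp x_j(X_{j+1}-X_j)$. Differentiating (\ref{Xj}) in space shows that $(\nabla X_j)$ is a martingale under $\e'$. Therefore, the matrices $D_j=\e'\nabla X_j\nabla X_j^T$ satisfy
$$
D_{-1}:=0\leq D_0\leq\ldots\leq D_r,\qquad\tr D_r\leq K.
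$$
Moving $\gamma_j$ in the direction $A$ adds $A$ to the covariance of $z_j$ and subtracts $A$ from the covariance of $z_{j+1}$. By the heat equation, these two changes contribute
$$
\frac12\e'\tr A\bigl(\nabla^2X_j+x_{j-1}\nabla X_j\nabla X_j^T\bigr)
\,\mbox{ and }\,
-\frac12\e'\tr A\bigl(\nabla^2X_j+x_{j}\nabla X_j\nabla X_j^T\bigr)
$$
to the derivative. For the second one, we use that $\exp x_jX_j$ is a Gaussian convolution of $\exp x_jX_{j+1}$. Summing by parts, we get
\begin{align*}
\frac{d}{dt}V_u(\pi_t)&=-\frac12\sum_{0\leq j\leq r}(x_j-x_{j-1})\tr\bigl((\gamma_j'-\gamma_j)D_j\bigr)\\
&=-\frac12\sum_{0\leq j\leq r}\tr\Bigl((D_j-D_{j-1})\int_{x_{j-1}}^1(\pi'-\pi)\Bigr),
\end{align*}
and, by (\ref{order}), this is at most $\delta\tr D_r/2$.
\qed

\section{Synchronizing the overlaps at a maximum point}\label{Sec3}

We use the perturbation from \cite{PPSG, PVS}. Let $\theta$ range over the countable set of lists consisting of integers $p,k,n_1,\ldots,n_k\geq1$ and vectors $\lambda^1,\ldots,\lambda^k\in([-1,1]\cap\mathbb{Q})^\kappa$, and let
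$$
C^\theta_{\ell,\ell'}=\prod_{i\leq k}\bigl(R_{\ell,\ell'}^{\circ p}\lambda^i,\lambda^i\bigr)^{n_i},
$$
where $R^{\circ p}$ is the entrywise power. If $\sigma(1),\ldots,\sigma(\kappa)$ are the columns of $\sigma$, then $(R_{\ell,\ell'}^{\circ p}\lambda,\lambda)$ is the scalar product of the tensors $N^{-p/2}\sum_i\lambda_i\sigma(i)^{\otimes p}$ built from $\sigma^\ell$ and $\sigma^{\ell'}$. Hence, $C^\theta$ is a covariance on $\Sigma_N$, and its diagonal is constant because $R_{\ell,\ell}=I$. The Ghirlanda--Guerra identities for these kernels read
\begin{equation}
\e f\,C^\theta_{1,n+1}=\frac1n\,\e f\ \e C^\theta_{1,2}+\frac1n\sum_{\ell=2}^n\e f\,C^\theta_{1,\ell},
\label{GG}
\end{equation}
for all $\theta$, all $n\geq2$ and all bounded continuous functions $f$ of $(R_{\ell,\ell'})_{\ell,\ell'\leq n}$. The following result is Theorem 3 in \cite{PPSG}, which was restated for general vector spins in Section 5 of \cite{PVS}.

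\begin{theorem}[Panchenko]\label{ThSync}
Let $(R_{\ell,\ell'})_{\ell,\ell'\geq1}$ be a bounded positive-semidefinite random array of $\kappa\times\kappa$ blocks, with constant diagonal blocks, whose law is invariant under finite permutations of the replica indices. If it satisfies (\ref{GG}), then there is a non-decreasing Lipschitz function $\Phi\colon\Reals^+\to\Gamma_\kappa$ such that $R_{\ell,\ell'}=\Phi(\tr R_{\ell,\ell'})$ almost surely for $\ell\neq\ell'$.
\end{theorem}

We enumerate the lists $\theta$ by $j\geq1$, and let $h_j(\sigma)$ be independent centered Gaussian processes whose covariances $C^j$ are positive multiples of the corresponding $C^\theta$, with variances at most $4^{-j}$. For $w\in[0,3]^N$ and $s_N=N^{3/8}$, let
$$
h_w(\sigma)=s_N\sum_{j\leq N}w_jh_j(\sigma),\qquad Q_N(w)=6s_N^2\sum_{j\leq N}\Bigl(w_j-\frac32\Bigr)^2.
$$
Let $\mu_N$ be a random finite measure on $\Sigma_N$, independent of $(h_j)$, and set
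$$
\psi_N(w)=\log\int\exp h_w(\sigma)\,d\mu_N(\sigma),\qquad\varphi_N(w)=\e\psi_N(w).
$$
By Jensen's inequality,
\begin{equation}
0\leq\varphi_N(w)-\varphi_N(0)\leq Ls_N^2=o(N).
\label{small}
\end{equation}
We write $\la\,\cdot\,\ra$ for the average over independent replicas from the probability measure proportional to $\exp h_w\,d\mu_N$.

\begin{lemma}\label{LemGG}
Suppose that $\sup_w\e|\psi_N(w)-\varphi_N(w)|\leq L\sqrt N$, and that $w=w^N$ maximizes $\varphi_N-Q_N$ on $[0,3]^N$. Then every subsequential limit of the overlap array under $\e\la\,\cdot\,\ra$ satisfies (\ref{GG}).
\end{lemma}
\textbf{Proof.} Fix $j$. By Gaussian integration by parts,
$$
\partial_j\varphi_N=s_N\e\la h_j\ra=s_N^2w_j\bigl(C^j_{1,1}-\e\la C^j_{1,2}\ra\bigr),
$$
so $|\partial_j\varphi_N|\leq3s_N^2/2$, and the penalty forces $w_j\in[1,2]$ at the maximum. Comparing with $w\pm te_j$ for $0<t\leq1$, we get
\begin{equation}
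\varphi_N(w+te_j)+\varphi_N(w-te_j)-2\varphi_N(w)\leq12s_N^2t^2.
\label{semi}
\end{equation}
Letting $t\downarrow0$ gives $\e\la(h_j-\la h_j\ra)^2\ra\leq12$. Since $\psi_N$ and $\varphi_N$ are convex, their derivatives lie between their left and right difference quotients, and (\ref{semi}) implies that
$$
s_N\,\e\bigl|\la h_j\ra-\e\la h_j\ra\bigr|=\e\bigl|\partial_j\psi_N(w)-\partial_j\varphi_N(w)\bigr|\leq12s_N^2t+\frac{L\sqrt N}{t}.
$$
With $t=N^{1/4}/s_N$, we conclude that $\e\la|h_j-\e\la h_j\ra|\ra\leq LN^{1/4}=o(s_N)$. On the other hand, integration by parts shows that $\e\la fh_j(\sigma^1)\ra-\e\la f\ra\e\la h_j\ra$ equals
$$
s_Nw_j\Bigl(\e\la f\ra\e\la C^j_{1,2}\ra+\sum_{\ell=2}^n\e\la fC^j_{1,\ell}\ra-n\,\e\la fC^j_{1,n+1}\ra\Bigr),
$$
where the constant diagonal terms have cancelled. Dividing by $s_Nw_j$ gives (\ref{GG}) in the limit.
\qed

\medskip
Let $\xi(\sigma)$ and $y$ be the projection and the mark of a new independent pattern. We can now compute its effect on the free energy.

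\begin{lemma}\label{LemCav}
In the setting of Lemma \ref{LemGG}, consider a subsequence along which the overlap array converges in distribution. There exist a non-decreasing path $p\colon(0,1)\to\Gamma_\kappa$ and paths $p_n\in\Pi$ converging to $p$ in $L^1$, such that the limit of $R_{1,2}$ is distributed as $p(U)$ with $U$ uniform on $(0,1)$ and, for all $u\in C_b$,
\begin{equation}
\lim_{N\to\infty}\e\log\bigl\la\exp u(\xi(\sigma),y)\bigr\ra=\lim_{n\to\infty}V_u(p_n).
\label{cavity}
\end{equation}
\end{lemma}
\textbf{Proof.} Theorem \ref{ThSync} applies to the limiting array, and we let $p$ be the composition of $\Phi$ with the quantile function of $\tr R_{1,2}$. Since the overlaps have operator norm at most one, $p\leq I$. By (\ref{GG}), the array of traces satisfies the scalar Ghirlanda--Guerra identities. It is therefore ultrametric \cite{PUltra}, and off the diagonal it is the limit in distribution of the cascade arrays obtained by discretizing this quantile function (Theorems 2.13 and 2.17 in \cite{SKmodel}). Applying $\Phi$, we obtain discretizations $p_n\in\Pi$ of $p$ such that the arrays with blocks $\gamma_{\omega^\ell\wedge\omega^{\ell'}}$ off the diagonal and $I$ on the diagonal converge in distribution to our array.

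Given the replicas, the vectors $\xi(\sigma^\ell)$ are jointly Gaussian with $\e\xi(\sigma^\ell)\xi(\sigma^{\ell'})^T=R_{\ell,\ell'}$. Hence, the $k$th moment of $\la\exp u(\xi(\sigma),y)\ra$ is the average of a bounded continuous function of $(R_{\ell,\ell'})_{\ell,\ell'\leq k}$. The $k$th moment of $\la\exp u(z,y)\ra_{p_n}$ is the average of the same function of the cascade array. Both random variables take values in a fixed compact subset of $(0,\infty)$, where the logarithm is a uniform limit of polynomials, so (\ref{cavity}) follows from (\ref{Vrep}).
\qed

\section{Upper bound via cascade fields}\label{Sec4}

Fix $\pi\in\Pi_0$ and its cascade $(v_\omega)$. Given $A=(A_0,\ldots,A_r)\in\Gamma_\kappa^{r+1}$, attach to each vertex of the tree at depth $j$, including the root, an independent $N\times\kappa$ matrix whose rows are i.i.d. centered Gaussian vectors with covariance $A_j$. Let $Z_\omega$ be the sum of these matrices along the path to $\omega$. The field $\tr(\sigma^TZ_\omega)$ has covariance
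\begin{equation}
\e\tr\bigl((\sigma^1)^TZ_{\omega^1}\bigr)\tr\bigl((\sigma^2)^TZ_{\omega^2}\bigr)=N\sum_{j\leq\omega^1\wedge\omega^2}\tr(A_jR_{1,2}).
\label{CovZ}
\end{equation}
We write $|A|=\sum_j\tr A_j$ and, for $0\leq j\leq r+1$,
\begin{equation}
B_j=I-\int_{x_{j-1}}^1\pi(s)\,ds.
\end{equation}
In this section, $\Lambda_j$ is given by (\ref{Lambda}) with $C=0$. Summation by parts shows that, for $0\leq j\leq r$,
\begin{equation}
B_j=\Lambda_j+x_{j-1}\gamma_j\ \mbox{ and }\ B_{j+1}=\Lambda_j+x_j\gamma_j.
\label{BL}
\end{equation}
We first bound the free energy of the field alone.

\begin{lemma}\label{LemField}
For large $N$ and all $A\in\Gamma_\kappa^{r+1}$, with $L$ independent of $A$,
$$
\frac1N\e\log\sum_\omega v_\omega\int\exp\tr(\sigma^TZ_\omega)\,d\sigma\leq S(\pi)+\frac12\sum_{0\leq j\leq r}\tr(A_jB_j)+\frac{L(1+|A|)}{\sqrt N}.
$$
\end{lemma}
\textbf{Proof.} \emph{Step 1.} The function $J(Z)=\int\exp\tr(\sigma^TZ)\,d\sigma$ is convex and invariant under right multiplication by orthogonal matrices. Since every contraction is a convex combination of orthogonal matrices, $J(Z)\leq J(ZP^{1/2})$ whenever $P\geq I$. Given a positive-definite matrix $b$, let $Y$ be an $N\times\kappa$ matrix with i.i.d. centered Gaussian rows of covariance $b^{-1}$. In the polar decomposition $Y=\sigma P^{1/2}$, where $P=Y^TY/N$, the factor $\sigma$ is uniform on $\Sigma_N$ and independent of $P$. Therefore,
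$$
\exp\frac12\tr(Zb^{-1}Z^T)=\e J(ZP^{1/2})\geq J(Z)\,\mathbb{P}\bigl(I\leq P\leq(1+N^{-1/2})I\bigr).
$$
For $b=I$, the last probability is bounded away from zero by the central limit theorem. For general $b$, the density of $Y$ relative to that case is $(\det b)^{N/2}\exp(-N\tr((b-I)P)/2)$. This gives
\begin{equation}
\log J(Z)\leq\frac12\tr(Zb^{-1}Z^T)+\frac N2\bigl(\tr b-\kappa-\log\det b\bigr)+\frac{\sqrt N}{2}\tr b+L.
\label{JZ}
\end{equation}

\emph{Step 2.} Let $b_0=\Lambda_0^{-1}$ and $b_j=b_{j-1}+x_{j-1}A_j$ for $1\leq j\leq r$. If $\eta$ is a centered Gaussian vector with covariance $A_j$, then
$$
\frac{1}{x_{j-1}}\log\e\exp\frac{x_{j-1}}{2}\bigl(b_j^{-1}(z+\eta),z+\eta\bigr)=\frac12(b_{j-1}^{-1}z,z)+\frac{1}{2x_{j-1}}\log\frac{\det b_j}{\det b_{j-1}}.
$$
We use (\ref{JZ}) with $b=b_r$, and then fact (a) conditionally on the field at the root. Up to the error $L(1+|A|)/\sqrt N$, twice the left hand side in the lemma is bounded by
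\begin{equation}
\tr b_r-\kappa+\sum_{1\leq j\leq r}c_j\log\det b_j-\frac{1}{x_0}\log\det b_0+\tr(A_0b_0^{-1}),
\label{Gbound}
\end{equation}
where $c_j=x_{j-1}^{-1}-x_j^{-1}>0$.

\emph{Step 3.} By (\ref{BL}), the last term in (\ref{Gbound}) equals $\tr(A_0B_0)$. Using $A_j=(b_j-b_{j-1})/x_{j-1}$, $B_{r+1}=I$ and (\ref{BL}), we also get
$$
\tr b_r-\sum_{1\leq j\leq r}\tr(A_jB_j)=-\sum_{1\leq j\leq r}c_j\tr(b_j\Lambda_j)+\frac{\kappa}{x_0}+\tr(\Lambda_0^{-1}\gamma_0).
$$
Finally, $\log\det b_j-\tr(b_j\Lambda_j)\leq-\kappa-\log\det\Lambda_j$ and $\sum_jc_j=x_0^{-1}-1$. Therefore, (\ref{Gbound}) exceeds $\sum_{0\leq j\leq r}\tr(A_jB_j)$ by at most
$$
\tr(\Lambda_0^{-1}\gamma_0)+\frac{1}{x_0}\log\det\Lambda_0-\sum_{1\leq j\leq r}c_j\log\det\Lambda_j,
$$
which is $2S(\pi)$.
\qed

\begin{lemma}\label{LemUp}
For smooth $u$ and $\pi\in\Pi_0$, we have $\limsup_{N\to\infty}F_N(u)\leq\alpha V_u(\pi)+S(\pi)$.
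\end{lemma}
\textbf{Proof.} \emph{Step 1.} For $t\in[0,\alpha]$, let $H_t$ be the Hamiltonian (\ref{Ham}) with a Poisson number of patterns of mean $tN$, and let
$$
\varphi_N(t,A,w)=\e\log\sum_\omega v_\omega\int\exp\bigl(H_t(\sigma)+\tr(\sigma^TZ_\omega)+h_w(\sigma)\bigr)\,d\sigma.
$$
Since $u$ is bounded, $N^{-1}\varphi_N(\alpha,0,w)=F_N(u)+o(1)$ uniformly in $w$, by (\ref{small}).

For bounded $A$, the concentration assumption of Lemma \ref{LemGG} holds. Indeed, by fact (b), the logarithm is within $L$ in $L^1$ of the corresponding value $Y_0$, which is a function of the patterns, the perturbation and the field at the root. Adding a pattern changes $Y_0$ by at most $\|u\|_\infty$, and $Y_0$ is $L\sqrt N$-Lipschitz in the standard Gaussian variables defining the other two. The Poisson and Gaussian Poincar\'e inequalities bound its variance by $LN$.

\emph{Step 2.} Fix $\eps>0$, let $K$ be as in Lemma \ref{LemMon}, and consider
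\begin{align*}
\Psi_N(t,A,w)={}&\frac{\varphi_N(t,A,w)-Q_N(w)}{N}-\frac12\sum_{0\leq j\leq r}\tr\bigl(A_j(B_j+\eps I)\bigr)\\
&-t\bigl(V_u(\pi)+(K+1)\eps\bigr).
\end{align*}
By Lemma \ref{LemField} and (\ref{small}), for large $N$ we have $\Psi_N\leq L-\eps|A|/4$ and
\begin{equation}
\sup_{A,w}\Psi_N(0,A,w)\leq S(\pi)+o(1).
\label{t0}
\end{equation}
Also, $\Psi_N(0,0,w^0)\geq0$ for $w^0=(3/2,\ldots,3/2)$. Hence, $\Psi_N$ attains its maximum at a point $(t_N,A^N,w^N)$ with $A^N$ bounded in $N$. We will show that $t_N=0$ for large $N$. Then $\Psi_N(\alpha,0,w^0)$ is bounded by (\ref{t0}), and letting $\eps\downarrow0$ proves the lemma.

\emph{Step 3.} Suppose that $t_N>0$ along a subsequence, on which we can assume that the overlap array at the maximum point converges in distribution. Let $p$ and $p_n$ be the paths from Lemma \ref{LemCav}. The derivative of $\Psi_N$ in $t$ is non-negative at this point. Since $\partial_t\varphi_N=N\e\log\la\exp u(\xi(\sigma),y)\ra$, we obtain
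\begin{equation}
\lim_{n\to\infty}V_u(p_n)\geq V_u(\pi)+(K+1)\eps.
\label{contra}
\end{equation}

Next, we can always add a positive multiple of $\lambda\lambda^T$ to $A_j$, for any unit vector $\lambda$. By (\ref{CovZ}) and integration by parts, the derivative of $N^{-1}\varphi_N$ in this direction is
$$
\frac12\Bigl(1-\e\bigl\la(R_{1,2}\lambda,\lambda)\I(\omega^1\wedge\omega^2\geq j)\bigr\ra\Bigr).
$$
The corresponding derivative of $\Psi_N$ is non-positive, so
$$
\e\bigl\la(R_{1,2}\lambda,\lambda)\I(\omega^1\wedge\omega^2\geq j)\bigr\ra\geq\int_{x_{j-1}}^1(\pi(s)\lambda,\lambda)\,ds-\eps.
$$
By fact (c), for any real $c$ the left hand side is at most
$$
\e\bigl\la\bigl((R_{1,2}\lambda,\lambda)-c\bigr)_+\bigr\ra+c(1-x_{j-1}).
$$
Here synchronization is used once more: the function $(p(s)\lambda,\lambda)$ is non-decreasing for every $\lambda$. Taking $c$ equal to its right limit at $x_{j-1}$ and letting $N\to\infty$, we get
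$$
\int_x^1\bigl((p(s)-\pi(s))\lambda,\lambda\bigr)\,ds\geq-\eps
$$
for $x=x_{-1},\ldots,x_{r-1}$. This is also true for $x=1$. Between consecutive points the left hand side is concave in $x$, because $\pi$ is constant there, so the inequality holds on all of $[0,1]$. Thus, $p_n$ and $\pi$ satisfy (\ref{order}) with $\delta=\eps+o(1)$, and Lemma \ref{LemMon} contradicts (\ref{contra}).
\qed

\section{Lower bound via exchange of patterns}\label{Sec5}

The starting point is that the entropy is itself the functional of a pattern. Let $q_C(z)=-(C^{-1}z,z)/2$. If $\eta$ is a centered Gaussian vector with covariance $D$, then
$$
\frac1x\log\e\exp xq_\Lambda(z+\eta)=q_{\Lambda+xD}(z)-\frac{1}{2x}\log\frac{\det(\Lambda+xD)}{\det\Lambda},
$$
so the recursion (\ref{Xj}) can be solved explicitly and
\begin{equation}
V_{q_C}(x,\gamma)=-S_C(x,\gamma).
\label{VS}
\end{equation}
For small $C$, such a pattern forces the weights to be almost orthogonal to it, which in effect removes one dimension. This suggests starting from $N$ quadratic patterns and exchanging them gradually for $\alpha N$ patterns with the potential $u$.

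Fix $\eps>0$ and write $q=q_{\eps I}$. To stay within $C_b$, we use the truncation $q^T=\max(q,-T)$. For $\pi\in\Pi$, two applications of Jensen's inequality in (\ref{Vrep}) give
\begin{align}
V_{q^T}(\pi)-V_q(\pi)&\leq\e\log\bigl(1+e^{-T}\la e^q\ra_\pi^{-1}\bigr)\leq\e\log\bigl(1+e^{-T-\la q\ra_\pi}\bigr)\nonumber\\
&\leq\e\log\bigl(1+e^{-T-q(z)}\bigr)=:\delta_T,
\label{trunc}
\end{align}
where $z$ is standard Gaussian. Notice that $\delta_T$ does not depend on $\pi$ and vanishes as $T\to\infty$. The free energy of the initial system can be bounded by the second moment method.

\begin{lemma}\label{LemQuad}
If the number of patterns is $M=N-2\kappa-1$, then
$$
\liminf_{N\to\infty}F_N(q^T)\geq\frac\kappa2\log\frac{\eps}{1+\eps}.
$$
\end{lemma}
\textbf{Proof.} Let $Z=\int\exp\sum_{a\leq M}q(\xi_a(\sigma))\,d\sigma$, so that $\e Z=(\eps/(1+\eps))^{\kappa M/2}$. For two configurations with overlap $R$,
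$$
\frac{\e\exp\bigl(q(\xi(\sigma^1))+q(\xi(\sigma^2))\bigr)}{\bigl(\e\exp q(\xi(\sigma^1))\bigr)^2}=\det\Bigl(I-\frac{R^TR}{(1+\eps)^2}\Bigr)^{-1/2}\leq\det(I-R^TR)^{-1/2}.
$$
Under $d\sigma^1d\sigma^2$, the overlap is distributed as a $\kappa\times\kappa$ corner of a Haar orthogonal matrix. Its density on $\{R^TR<I\}$ is $c_N\det(I-R^TR)^{(N-2\kappa-1)/2}$ (see Chapter 7 in \cite{Eaton}), and integrating over matrices with entries of order $N^{-1/2}$ shows that $c_N\leq LN^{\kappa^2/2}$. The determinants cancel, and we get $\e Z^2\leq LN^{\kappa^2/2}(\e Z)^2$.

By the Paley--Zygmund inequality, $Z\geq\e Z/2$ with probability at least $N^{-\kappa^2/2}/L$. The partition function of $q^T$ is at least $Z$. By the bounded differences inequality, its logarithm exceeds its mean by $N^{2/3}$ with probability at most $\exp(-N^{1/3}/L)$. Comparing the two probabilities gives $NF_N(q^T)\geq\log(\e Z/2)-N^{2/3}$ for large $N$.
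\qed

\begin{lemma}\label{LemLow}
For all $u\in C_b$ and $\eps>0$,
\begin{equation}
\liminf_{N\to\infty}F_N(u)\geq\inf_{\pi\in\Pi}\bigl(\alpha V_u(\pi)+S_{\eps I}(\pi)\bigr)+\frac\kappa2\log\frac{\eps}{1+\eps}.
\label{low}
\end{equation}
\end{lemma}
\textbf{Proof.} For $t\in[0,1]$, let $H_t$ consist of two independent Poisson families of patterns: one of mean size $t\alpha N$ with the potential $u$, and one of mean size $(1-t)N$ with the potential $q^T$. Let
$$
\varphi_N(t,w)=\e\log\int\exp\bigl(H_t(\sigma)+h_w(\sigma)\bigr)\,d\sigma,
\qquad
\Psi_N(t)=\frac1N\max_w\bigl(\varphi_N(t,w)-Q_N(w)\bigr).
$$
The concentration assumption of Lemma \ref{LemGG} follows from the Poincar\'e inequalities, as in the proof of Lemma \ref{LemUp}. By (\ref{small}) and Lemma \ref{LemQuad},
\begin{equation}
\Psi_N(1)=F_N(u)+o(1),\qquad\Psi_N(0)\geq\frac\kappa2\log\frac{\eps}{1+\eps}-o(1).
\label{ends}
\end{equation}
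Differentiating the Poisson weights, we get
\begin{equation}
\frac1N\partial_t\varphi_N(t,w)=\alpha\,\e\log\bigl\la\exp u(\xi(\sigma),y)\bigr\ra-\e\log\bigl\la\exp q^T(\xi(\sigma))\bigr\ra.
\label{deriv}
\end{equation}
This is bounded, so $\Psi_N$ is Lipschitz, and there is a point of differentiability $t_N\in(0,1)$ with $\Psi_N'(t_N)\leq\Psi_N(1)-\Psi_N(0)$. If $w^N$ is a maximizer at $t_N$, then the function $\Psi_N(t)-N^{-1}\varphi_N(t,w^N)$ is minimal at $t_N$. Hence, $\Psi_N'(t_N)$ equals (\ref{deriv}) evaluated at $(t_N,w^N)$.

Take a subsequence along which $F_N(u)$ tends to its lower limit and the overlap array at $(t_N,w^N)$ converges. The two terms in (\ref{deriv}) involve the same Gibbs measure, so Lemma \ref{LemCav} expresses both through the same paths $p_n$. Using (\ref{trunc}) and (\ref{VS}),
$$
\lim_{N\to\infty}\Psi_N'(t_N)=\lim_{n\to\infty}\bigl(\alpha V_u(p_n)-V_{q^T}(p_n)\bigr)\geq\inf_{\pi\in\Pi}\bigl(\alpha V_u(\pi)+S_{\eps I}(\pi)\bigr)-\delta_T.
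$$
It remains to combine this with (\ref{ends}) and let $T\to\infty$.
\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThFE}.} By Lemma \ref{LemCont}, we can assume that $u$ is smooth, and then the upper bound is Lemma \ref{LemUp}. Given $\pi\in\Pi$, let $\pi'=\pi/(1+\eps)\in\Pi_0$. For $j\leq r$, the matrices (\ref{Lambda}) for $\pi'$ and $C=0$ are those for $\pi$ and $C=\eps I$, divided by $1+\eps$. Therefore,
$$
S_{\eps I}(\pi)+\frac\kappa2\log\frac{\eps}{1+\eps}=S(\pi').
$$
Moreover, (\ref{order}) holds with $\delta=\eps$, so $V_u(\pi)\geq V_u(\pi')-K\eps/2$. The right hand side of (\ref{low}) is thus at least $\PP(u)-\alpha K\eps/2$, and we let $\eps\downarrow0$.
\qed

\section{The zero temperature limit}\label{Sec6}

Let $E_N(u)=N^{-1}\e\max_\sigma H_N^u(\sigma)$, so that $F_N(u)\leq E_N(u)$. We also need a bound in the other direction. For $0<\delta\leq1$, the space $\Sigma_N$ can be covered by $(L/\delta)^{\kappa N}$ balls of radius $\delta\sqrt N$ in the Hilbert--Schmidt norm. Since it is homogeneous, each such ball has measure at least $(\delta/L)^{\kappa N}$. If $u$ is Lipschitz in $z$ with constant $\|u\|_{\rm Lip}$, then $H_N^u$ differs on this ball from its value at the center by at most $\|u\|_{\rm Lip}\delta\sqrt M\|G\|$. Integrating over the ball centered at a maximizer, we get
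\begin{equation}
E_N(u)\leq F_N(u)+L\delta\|u\|_{\rm Lip}+\kappa\log\frac L\delta.
\label{Laplace}
\end{equation}
Applying this to $\beta u$ with $\delta=1/\beta$ and using Theorem \ref{ThFE}, we see that the two limits
\begin{equation}
E(u):=\lim_{N\to\infty}E_N(u)=\lim_{\beta\to\infty}\frac{\PP(\beta u)}{\beta}
\label{Eu}
\end{equation}
exist and are equal. By Lemma \ref{LemCont}, this extends to all $u\in C_b$, and $E$ is continuous under bounded convergence. By the bounded differences inequality and the Borel--Cantelli lemma, the maximum and the logarithm of the partition function, divided by $N$, converge almost surely to the limits of their means.

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThGS}.} We have to show that $E(u)=\EE(u)$. We will use the scaling relations
\begin{equation}
V_{\beta u}(x,\gamma)=\beta V_u(\beta x,\gamma),\qquad S_{C/\beta}(x,\gamma)=\beta S_C(\beta x,\gamma),
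\label{scaling}
\end{equation}
which are immediate from the definitions.

Fix $(r,x,\gamma,C)$. For large $\beta$, let $K_\beta=(I-C/\beta)^{1/2}$, and let $\pi_\beta\in\Pi_0$ be the path with the parameters
$$
\frac{x_0}{\beta}<\ldots<\frac{x_r}{\beta}<1,\qquad K_\beta\gamma_0K_\beta\leq\ldots\leq K_\beta\gamma_{r+1}K_\beta=I-\frac C\beta.
$$
Its matrices $\Lambda_j$, multiplied by $\beta$, converge to those in (\ref{Lambda}). Since $\beta^{-1}\log\det(C/\beta)\to0$, it follows that $\beta^{-1}S(\pi_\beta)\to S_C(x,\gamma)$. Carrying out the first step of the recursion, we can write $\beta^{-1}V_{\beta u}(\pi_\beta)=V_{u_\beta}(x,\gamma)$, where
$$
u_\beta(z,y)=\frac1\beta\log\e_\eta\exp\beta u\bigl(K_\beta z+(C/\beta)^{1/2}\eta,y\bigr)
$$
and $\eta$ is standard Gaussian. These functions are bounded by $\|u\|_\infty$ and converge pointwise to $u^C$ by Laplace's method. By dominated convergence and (\ref{Eu}), we get $E(u)\leq\alpha V_{u^C}(x,\gamma)+S_C(x,\gamma)$. Hence, $E(u)\leq\EE(u)$.

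For the opposite inequality, fix $c>0$ and $C=cI$. We apply Lemma \ref{LemLow} to the potential $\beta u^C$ with $\eps=c/\beta$. By (\ref{scaling}),
$$
\frac{\PP(\beta u^C)}{\beta}\geq\inf_{(x,\gamma)\in\Pi}\bigl(\alpha V_{u^C}(\beta x,\gamma)+S_C(\beta x,\gamma)\bigr)-\frac{\kappa}{2\beta}\log\Bigl(1+\frac\beta c\Bigr).
$$
The infimum is at least $\EE(u)$, so $E(u^C)\geq\EE(u)$. As $c\downarrow0$, we have $u^C\to u$ boundedly, and therefore $E(u)\geq\EE(u)$.
\qed

\section{Attainable distributions and margins}\label{Sec7}

The convexity of the limit of $\FF_N$ will come from the absence of first order transitions in the potential.

\begin{lemma}\label{LemDiff}
For any $u_1,\ldots,u_k\in C_b$, the function $\lambda\mapsto\PP(\sum_i\lambda_iu_i)$ is convex and differentiable on $\Reals^k$.
\end{lemma}
\textbf{Proof.} It is convex as a limit of convex functions. By (\ref{Vrep}), the second derivative of $t\mapsto V_{u+tv}(\pi)$ is an average variance of $v$, so it is at most $\|v\|_\infty^2$. Using in (\ref{Parisi}) a path that is almost optimal for $u$, we get
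$$
\PP(u+v)+\PP(u-v)-2\PP(u)\leq\alpha\|v\|_\infty^2.
$$
A convex function with this property has equal one-sided derivatives in every direction, and so is differentiable.
\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThPP}.} Let $(u_i)_{i\geq1}$ be bounded Lipschitz functions such that every $u\in C_b$ is a bounded limit of functions from this family, and such that their integrals determine weak convergence. Almost surely, the limits in Theorems \ref{ThFE} and \ref{ThGS} hold without expectations for all finite rational linear combinations of these functions, and hence for all real ones. Almost surely, the empirical law of the marks converges and $\|G\|^2\leq LN$ for large $N$, so the union of the sets $\FF_N$ is tight by (\ref{second}). We work on this event. It is enough to show that every limit point of a sequence $\nu_N\in\FF_N$ belongs to $\FF$, and that every $\nu\in\FF$ is the limit of such a sequence.

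A limit point $\nu$ satisfies $\alpha\int u_i\,d\nu\leq\EE(u_i)$ for all $i$. Both sides are continuous under bounded convergence, so $\nu\in\FF$.

Conversely, fix $\nu\in\FF$, $k\geq1$ and $\eps>0$. For $\lambda\in\Reals^k$, let $u_\lambda=\sum_{i\leq k}\lambda_iu_i$ and
$$
\phi(\lambda)=\PP(u_\lambda)-\alpha\int u_\lambda\,d\nu\geq\PP(u_\lambda)-\EE(u_\lambda).
$$
By (\ref{Laplace}) with $\delta=(1+|\lambda|)^{-1}$, we have $\phi(\lambda)\geq-L\log(2+|\lambda|)$. Therefore, the function $\phi(\lambda)+\eps(1+|\lambda|^2)^{1/2}$ attains its minimum, and at this point $|\nabla\phi(\lambda)|\leq\eps$ by Lemma \ref{LemDiff}. Consider the Gibbs measure with the potential $u_\lambda$. By Markov's inequality, for $t>0$ the Gibbs probability that $\pm(N^{-1}H_N^{u_i}-\partial_i\PP(u_\lambda))>\eps$ is at most
$$
\exp N\bigl(\PP(u_\lambda\pm tu_i)-\PP(u_\lambda)\mp t\,\partial_i\PP(u_\lambda)-t\eps+o(1)\bigr),
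$$
where $\partial_i$ is the derivative in $\lambda_i$. For small $t$, this tends to zero by differentiability. Since $N^{-1}H_N^{u_i}(\sigma)=(M/N)\int u_i\,d\nu_\sigma$, for large $N$ there exists $\sigma$ such that
$$
\Bigl|\int u_i\,d\nu_\sigma-\int u_i\,d\nu\Bigr|\leq\frac{3\eps}{\alpha}\ \mbox{ for all }i\leq k.
$$
As $k$ and $\eps$ are arbitrary, the distance from $\nu$ to $\FF_N$ tends to zero. In particular, the closed convex set $\FF$ is compact.
\qed

\medskip
\noindent
\textbf{Proof of Corollary \ref{CorERM}.} Identify the orthogonal complement of the columns of $\Theta_*$ with $\Reals^{N-d}$. The weights with given $(A,B)$ are exactly the matrices $\Theta_*A+\sigma B/\sqrt{N-d}$ with $\sigma\in\Sigma_{N-d}$. The components of the patterns in this complement are independent of the marks $(s_a,t_a)$, and the empirical risk equals $-\int u_{A,B}\,d\nu_\sigma$. This integral is jointly continuous in $(A,B)$ and the measure, so the claim follows from Theorems \ref{ThGS} and \ref{ThPP}.
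\qed

\medskip
To pass from most of the constraints to all of them, we need to turn an error that is small on average into one that is small uniformly.

\begin{lemma}\label{LemKashin}
With probability tending to one, for every $e\in\Reals^M$ there is $\Delta\in\Reals^N$ such that both $|\Delta|$ and $\|G\Delta-e\|_\infty$ are at most $L|e|/\sqrt N$.
\end{lemma}
\textbf{Proof.} The convex set $\{G\Delta+e'\mid|\Delta|\leq1,\|e'\|_\infty\leq1\}$ has the support function $|G^T\lambda|+\|\lambda\|_1$, so it suffices to bound this function from below by $\sqrt N/L$ on the unit sphere of $\Reals^M$. Let $T$ be the set of unit vectors with $\|\lambda\|_1\leq c\sqrt N$. If $g$ is a standard Gaussian vector in $\Reals^M$ and $s>0$, then
$$
\e\max_{\lambda\in T}(\lambda,g)\leq sc\sqrt N+\bigl(M\,\e(|g(1)|-s)_+^2\bigr)^{1/2},
$$
which is at most $\sqrt N/4$ if we choose $s$ large and then $c$ small. By Gordon's inequality \cite{Gordon}, $\e\min_{\lambda\in T}|G^T\lambda|\geq\sqrt{N-1}-\sqrt N/4$. By Gaussian concentration, this minimum is at least $\sqrt N/2$ with probability tending to one. Outside $T$, we use the term $\|\lambda\|_1$.
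\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThMargin}.} Any $\Theta$ with $\|\Theta\|_{HS}=1$ can be written as $\sigma B/\sqrt N$, where $\sigma\in\Sigma_N$, $B\in\Gamma_\kappa$ and $\|B\|_{HS}=1$, and then $\Theta^Tg_a=B\xi_a(\sigma)$. If the optimal margin is at least $b$ along a subsequence, Theorem \ref{ThPP} gives a limit point $(B,\nu)$ of the pairs $(B,\nu_\sigma)$ with $\nu\in\FF$. By continuity of $f$, it satisfies $\nu(yf(Bz)\geq b)=1$. This proves the upper bound.

Conversely, suppose that $(b,B,\nu)$ satisfies this condition. The closed sets $K_y=\{v\mid yf(v)\geq b\}$ are non-empty for $y=\pm1$. Let $D(z,y)=\dist(Bz,K_y)^2$ and $u=-\min(D,T)$. Since $u\leq0$ and $\int u\,d\nu=0$, we have $\EE(u)=0$. Let $\la\,\cdot\,\ra$ be the Gibbs average for the potential $\beta u$, and write $D_a=D(\xi_a(\sigma),y_a)$. Since relative entropy is non-negative,
$$
\frac1N\e\Bigl\la\sum_{a\leq M}\min(D_a,T)\Bigr\ra\leq-\frac{F_N(\beta u)}{\beta}.
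$$
The factor contributed to the Gibbs measure by the pattern $a$ is a non-increasing function of $D_a$. By Chebyshev's association inequality, removing this factor can only increase the average of $(D_a-T)_+$. Therefore, $\e\la(D_a-T)_+\ra\leq\e(D(z,y)-T)_+$ with a standard Gaussian $z$. Letting $N\to\infty$, then $\beta\to\infty$ and then $T\to\infty$, and using (\ref{Eu}), we conclude that
$$
\lim_{N\to\infty}\frac1N\e\min_\sigma\sum_{a\leq M}D\bigl(\xi_a(\sigma),y_a\bigr)=0.
$$
Take a minimizer $\sigma$, let $\Theta=\sigma B/\sqrt N$, and let $e_a\in\Reals^\kappa$ be the displacement from $\Theta^Tg_a$ to a nearest point of $K_{y_a}$. Then $\sum_a|e_a|^2=o(N)$ in probability. Applying Lemma \ref{LemKashin} to each of the $\kappa$ coordinates, we find $\Theta'$ such that $\|\Theta'-\Theta\|_{HS}\to0$ and $\max_a\dist(\Theta'^Tg_a,K_{y_a})\to0$ in probability. Since $f$ is Lipschitz and homogeneous, the weights $\Theta'/\|\Theta'\|_{HS}$ have margin at least $b-o(1)$.
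\qed

\end{document}
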